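# Sharp persistence asymptotics for stationary Gaussian processes, fractional Brownian motion and random polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** A stationary Gaussian process whose correlation function has positive integral and is $O(|t|^{-\alpha})$ for some $\alpha>2$ stays below a given level on $[0,T]$ with probability $(c+o(1))e^{-\theta T}$. The threshold $2$ is sharp. We deduce that fractional Brownian motion stays below $1$ up to time $R$ with probability $(c+o(1))R^{H-1}$, for every Hurst index $H$. We also prove that a random $\pm1$ polynomial of even degree $n$ has no real zero with probability $(c+o(1))n^{-3/4}$. The same holds for all nondegenerate centred i.i.d. coefficients with finite moments of all orders.

## 1. Introduction

Fischer and Glynn [FG] study the proportion of time that a conventional confidence interval covers. Their key step is an exponential (Lamperti) time change, which turns a scale-invariant boundary problem for Brownian motion into a stationary one. They then use the Markov property of the resulting process.

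We apply the same step to problems that have no Markov property. There it has long been used to study decay exponents. We supply a substitute for the Markov property, Theorem 5, which is accurate enough to give the full asymptotics.

In Theorems 1 and 2, $X$ is a centred stationary Gaussian process with continuous paths and covariance $r$, where $r(0)=1$. Put
$$p_z(T)=\mathbb P(X_t\le z\text{ for all }t\in[0,T]),\qquad \varepsilon_\alpha(T)=T^{2-\alpha}(\log T)^\alpha .$$

### Stationary processes

The study of $p_z$ goes back to Slepian [Sl]. Feldheim, Feldheim and Mukherjee [FFM] proved $p_z(T)=e^{-\theta T+o(T)}$ under mild assumptions. To my knowledge, a constant prefactor was known only with special structure, such as a Markov representation or the Pfaffian structure of $r(t)=\operatorname{sech}(t/2)$ [FTZ].

Feng and Muirhead [FM] raise the problem of purely exponential asymptotics for smooth processes, and describe it as very challenging. They suggest that it might hold whenever $r(t)\sim t^{-\alpha}$ with $\alpha>1$. We show that it holds for $\alpha>2$, and that for positive correlations it fails when $1<\alpha\le2$.

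**Theorem 1.** Suppose that $|r(t)|\le K(1+|t|)^{-\alpha}$ for some $\alpha\in(2,3]$, and that $\int r>0$. For every $z\in\mathbb R$ there are $c_z,\theta_z\in(0,\infty)$ such that
$$p_z(T)=c_z\,e^{-\theta_zT}\bigl(1+O(\varepsilon_\alpha(T))\bigr).$$

**Theorem 2.** Suppose that $K^{-1}(1+|t|)^{-2}\le r(t)\le K(1+|t|)^{-\alpha}$ for some $\alpha>1$. Then $p_0(2T)\ge c\,p_0(T)^2\log T$ for some $c>0$ and all large $T$. In particular, $p_0(T)\asymp e^{-\theta T}$ fails for every $\theta$.

### Fractional Brownian motion

Let $\pi_H(R)=\mathbb P(\sup_{[0,R]}B_H\le1)$, where $B_H$ is fractional Brownian motion. Molchan [M1] proved $\pi_H(R)=R^{H-1+o(1)}$, and Aurzada [A] reduced the uncertainty to powers of $\log R$. Mönch [Mö] recently proved $\pi_H(R)\sim c_HR^{H-1}$ for $H<1/2$, using a total positivity property of that range. For $H>1/2$ the best bounds I know are those of Aurzada, Guillotin-Plantard and Pène [AGP]:
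$$c\,R^{H-1}(\log R)^{-1/(2H)}\le\pi_H(R)\le c'R^{H-1}.$$

**Theorem 3.** Let $Y$ be a continuous centred Gaussian process on $[0,\infty)$, self-similar with index $H>0$. If $X_t=e^{-Ht}Y(e^t)$ satisfies the hypotheses of Theorem 1, then for some $c\in(0,\infty)$,
$$\mathbb P\bigl(\sup\nolimits_{[0,R]}Y\le1\bigr)=c\,R^{-\theta_0}\bigl(1+O(\varepsilon_\alpha(\log R))\bigr).$$
In particular, for every $H\in(0,1)$,
$$\pi_H(R)=c_HR^{H-1}\Bigl(1+O\Bigl(\frac{(\log\log R)^3}{\log R}\Bigr)\Bigr).$$

For $H>1/2$ even the order of magnitude is new. For $H<1/2$ we add a rate of convergence to Mönch's theorem. Theorem 3 also covers integrated fractional Brownian motion and the Riemann–Liouville processes, whose time changes have positive, exponentially decaying correlations. Theorem 1 rules out the logarithmic correction for the former that was suggested in [M2, (12)].

### Random polynomials

Let $f_n(x)=\sum_{k=0}^n\xi_kx^k$, where $n$ is even and the $\xi_k$ are i.i.d. with mean $0$, variance $1$ and finite moments of all orders. For $\pm1$ coefficients, Littlewood and Offord bounded the probability of no real zero by $O(1/\log n)$. Dembo, Poonen, Shao and Zeitouni [DPSZ, Theorem 1.1] proved
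$$\mathbb P(f_n<0\text{ on }\mathbb R)=n^{-4\theta_*+o(1)},\tag{1.1}$$
where $\theta_*$ is the exponent $\theta_0$ for $r(t)=\operatorname{sech}(t/2)$. The value $\theta_*=3/16$ is due to Poplavskyi and Schehr [PS] and to FitzGerald, Tribe and Zaboronski [FTZ]. Ghosal and Mukherjee [GM] weakened the moment assumption in (1.1). We replace the factor $n^{o(1)}$ by a constant.

**Theorem 4.** There is $c\in(0,\infty)$, depending on the law of $\xi_0$, such that for even $n$,
$$\mathbb P(f_n\text{ has no real zero})=c\,n^{-3/4}\Bigl(1+O\Bigl(\frac{(\log\log n)^3}{\log n}\Bigr)\Bigr).$$

We do not evaluate the leading constants in these theorems.

### Method

Theorem 5 says that, given persistence on a long middle stretch, persistence on its left and on its right are nearly independent, with small *relative* error. We prove it by multiplying the covariance by $\operatorname{sech}(\eta t)$ for a small $\eta$. This barely changes the probabilities, but it creates an exact monotonicity property with exponential weights.

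Several ingredients have known sources. Lemma 2 couples Langevin dynamics as in Funaki and Spohn [FS]. The weights are in the spirit of Combes–Thomas estimates, and monotonicity is exploited as in Minty's trick. Lemma 4 is a relative of a shift inequality of Aurzada and Dereich [AD]. The use of strong approximation for $f_n$ follows [DPSZ].

We freely use Slepian's inequality, Prékopa's theorem, Gaussian concentration and Dudley's entropy bound.

## 2. Three inequalities for Gaussian orthants

In this section $S$ is finite and $X\sim N(0,C)$, where $C$ is a positive definite correlation matrix indexed by $S$. Inequalities between vectors or matrices are entrywise, and $\succeq$ is the positive semidefinite order. Put
$$\Psi(h)=-\log\mathbb P(X\le h),\qquad \mu(h)=-\nabla\Psi(h)\ge0 .$$
By Prékopa's theorem $\Psi$ is convex, so
$$\Psi(g)\ge\Psi(h)-\langle\mu(h),g-h\rangle.\tag{2.1}$$
Translating the orthant to the origin and differentiating the Gaussian density gives
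$$\mathbb E[X\mid X\le h]=-C\mu(h).\tag{2.2}$$

**Lemma 1.** $\langle\mu(h),C\mu(h)\rangle\le2\Psi(h)$.

*Proof.* Write $\mu=\mu(h)$. By (2.2) and Jensen's inequality,
$$\langle\mu,C\mu\rangle\le\log\mathbb E[e^{-\langle\mu,X\rangle}\mid X\le h]\le\tfrac12\langle\mu,C\mu\rangle+\Psi(h).\qquad\square$$

**Lemma 2.** Let $W$ be a diagonal matrix with positive diagonal such that $WC+CW\succeq0$. Then for all $h,h'$,
$$\langle W(h-h'),\mu(h)-\mu(h')\rangle\le0 .$$

*Proof.* Let $Q=C^{-1}$. Then $WQ+QW=Q(CW+WC)Q\succeq0$. For $k>0$ and a standard Brownian motion $\beta$ in $\mathbb R^S$, consider
$$dZ=-[QZ+k(Z-h)_+]\,dt+\sqrt2\,d\beta .$$
The drift is Lipschitz, and there is an invariant density proportional to
$$\exp\bigl(-\tfrac12\langle x,Qx\rangle-\tfrac k2|(x-h)_+|^2\bigr).$$
Call its mean $m_k$. Define $Z'$ and $m_k'$ in the same way from $h'$, with the same $\beta$. Start both processes from their invariant laws, independently of $\beta$.

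The process $U=(Z-h)-(Z'-h')$ is differentiable, and
$$\begin{aligned}\tfrac12\tfrac{d}{dt}\langle U,WU\rangle={}&\langle W(h-h'),Q(Z-Z')\rangle-\langle W(Z-Z'),Q(Z-Z')\rangle\\&-k\langle WU,(Z-h)_+-(Z'-h')_+\rangle .\end{aligned}$$
The second inner product is nonnegative because $WQ+QW\succeq0$. The third is nonnegative coordinate by coordinate. Hence
$$0\le\mathbb E\langle U_0,WU_0\rangle+2t\,\langle W(h-h'),Q(m_k-m_k')\rangle\qquad\text{for all }t>0,$$
so the last inner product is nonnegative. As $k\to\infty$, dominated convergence and (2.2) give $Qm_k\to-\mu(h)$ and $Qm_k'\to-\mu(h')$. $\square$

**Lemma 3.** Let $C'$ and $\Gamma$ be correlation matrices with $C'\le(1-\delta)C+\delta\Gamma$, where $0<\delta\le\frac12$. Let $\Psi'$ correspond to $C'$. Then
$$\Psi(h)-\Psi'(h)\le\delta\bigl(\Psi(0)+\langle\mu(h),\Gamma\mu(h)\rangle\bigr).$$

*Proof.* Let $V\sim N(0,\Gamma)$, $\lambda=(1-\delta)^{-1/2}$ and $\mu=\mu(h)$. By Slepian's inequality and (2.1),
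$$e^{-\Psi'(h)}\le\mathbb E\,e^{-\Psi(\lambda h-\lambda\sqrt\delta V)}\le\exp\bigl(-\Psi(h)+(\lambda-1)\langle\mu,h\rangle+\tfrac12\lambda^2\delta\langle\mu,\Gamma\mu\rangle\bigr).$$
Here $0\le\lambda-1\le\delta$ and $\lambda^2\le2$. Finally, (2.1) with $g=0$ gives $\langle\mu,h\rangle\le\Psi(0)$. $\square$

## 3. An approximate Markov property

Now let $(X_s)_{s\in S}$ be a centred Gaussian process with unit variances and a possibly singular covariance $C$. Either $S$ is finite, or $S\subset\mathbb R$ and both $X$ and the barriers $h$ are continuous. For $D\subset S$ put
$$P_D(h)=\mathbb P(X\le h\text{ on }D),\qquad\Psi_D(h)=-\log P_D(h).$$

Let $\tau:S\to\mathbb R$ be any function. It plays the role of logarithmic time. Write $d=|\tau(s)-\tau(t)|$. For finitely supported $p\ge0$, put
$$[p]^2=\sum_{j\in\mathbb Z}\Bigl(\sum_{s:\ j\le\tau(s)<j+1}p_s\Bigr)^2 .$$
For $K\ge1$ and $\alpha\in(2,3]$, consider the following conditions.

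- **(R1)** $|C(s,t)|\le K(1+d)^{-\alpha}$.
- **(R2)** $1-C(s,t)\ge K^{-1}\min(1,d^2)$.
- **(R3)** $\langle p,Cp\rangle\ge K^{-1}[p]^2$ for all finitely supported $p\ge0$.

In this section, implied constants and the meaning of "large $T$" depend only on $K$ and $\alpha$.

It suffices to prove the next two results for finite $S$ and positive definite $C$. Indeed, their hypotheses pass to subsets, and each $P_D(h)$ is a decreasing limit over finite subsets of $D$. On a finite set, $(1-\gamma)C+\gamma I$ satisfies the hypotheses with constant $2K$ for small $\gamma$, and its orthant probabilities converge to those of $C$ as $\gamma\downarrow0$.

**Lemma 4.** Assume (R3) and $|\tau|\le KT$, where $T\ge1$. Then for all $D\subset S$,
$$\sqrt{\Psi_D(h')}\le\sqrt{\Psi_D(h)}+O\bigl(\sqrt T\,\|h-h'\|_\infty\bigr).$$

*Proof.* We may take $D=S$. Lemma 1, (R3) and the Cauchy–Schwarz inequality give
$$[\mu(h)]^2\lesssim\Psi(h),\qquad\|\mu(h)\|_1^2\lesssim T\,\Psi(h).\tag{3.1}$$
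Thus $\|\nabla\sqrt\Psi\|_1\lesssim\sqrt T$. $\square$

**Theorem 5.** Assume (R1)–(R3). Let $T$ be large, and suppose that $|\tau|\le KT$ and $\Psi_S(0),\Psi_S(h)\le KT$. Let $S=A\sqcup M\sqcup B$, where $\inf_B\tau-\sup_A\tau\ge T/K$. Then
$$\bigl|\Psi_S(h)+\Psi_M(h)-\Psi_{A\cup M}(h)-\Psi_{M\cup B}(h)\bigr|\lesssim\varepsilon_\alpha(T).$$

*Proof.* We may assume that $A$ and $B$ are nonempty. Put
$$\eta=3K\frac{\log T}{T},\qquad\widetilde C(s,t)=C(s,t)\operatorname{sech}(\eta d).$$
Since sech is a positive definite function, $\widetilde C$ is a positive definite correlation matrix. Tildes denote quantities defined from $\widetilde C$.

**Step 1: replacing $C$ by $\widetilde C$.** Let $\Gamma(s,t)=(1+d^2/(4K^3))^{-1/2}$. This is a correlation matrix, being a mixture of Gaussian kernels. Let $C^+=\max(C,0)$ entrywise.

If $d\le2K$, then (R2) gives $1-C^+\ge d^2/(4K^3)$, while $1-\Gamma\le d^2/(8K^3)$. If $d\ge2K$, then (R1) gives $C^+\le1/(2+2d)$, while $\Gamma\ge1/(1+d)$. Hence
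$$\Gamma-C^+\gtrsim\min(d^2,1/d).$$
On the other hand,
$$|C-\widetilde C|\le K(1+d)^{-\alpha}\min(1,\eta^2d^2)\le K\eta^{\alpha-1}\min(d^2,1/d).$$
So $|C-\widetilde C|\le\delta(\Gamma-C^+)$ for some $\delta\asymp\eta^{\alpha-1}$. Both $C$ and $\widetilde C$ are at most $C^+$. Therefore Lemma 3 applies to the pair $C,\widetilde C$ in either order.

The entries of $\Gamma$ between the unit blocks $i$ and $j$ of $\tau$ are $O(1/(1+|i-j|))$. Thus $\langle p,\Gamma p\rangle\lesssim[p]^2\log T$ for $p\ge0$. Since $\delta\log T\to0$, the matrix $\widetilde C$ satisfies (R3) with constant $2K$. Now Lemma 3 and (3.1) give, for every $D\subset S$ and every $g$,
$$\Psi_D(g)-\widetilde\Psi_D(g)\lesssim\delta\log T\,\bigl(\Psi_D(0)+\Psi_D(g)\bigr),$$
$$\widetilde\Psi_D(g)-\Psi_D(g)\lesssim\delta\log T\,\bigl(\widetilde\Psi_D(0)+\widetilde\Psi_D(g)\bigr).$$
Use the second inequality with $g=0$ and then with $g=h$. This shows that $\widetilde\Psi_D(0),\widetilde\Psi_D(h)\lesssim T$. Consequently
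$$|\Psi_D(h)-\widetilde\Psi_D(h)|\lesssim\delta T\log T\lesssim\varepsilon_\alpha(T).$$
It remains to treat $\widetilde C$. From now on $X$, $\Psi=\Psi_S$ and $\mu$ refer to $\widetilde C$.

**Step 2: raising the barrier on $A$ and on $B$.** Let $\tau_0$ be the midpoint of $\sup_A\tau$ and $\inf_B\tau$. Let $W$ be diagonal with entries $w_s=e^{2\eta(\tau(s)-\tau_0)}$. Then
$$(w_s+w_t)\widetilde C(s,t)=2\sqrt{w_sw_t}\,C(s,t),$$
so $W\widetilde C+\widetilde CW\succeq0$ and Lemma 2 applies.

Put $a=T\mathbf 1_A$ and $b=T\mathbf 1_B$. Since $w\le T^{-3}$ on $A$ and $w\ge T^3$ on $B$,
$$\|Wa\|_\infty\le T^{-2},\qquad\|W^{-1}b\|_\infty\le T^{-2}.$$
By Lemma 4, monotonicity of $\Psi$ and (3.1),
$$\|\mu(g)\|_1\lesssim T\qquad\text{whenever }g\ge h-1.\tag{3.2}$$

Fix a sign and put $e=\mp W^{-1}b$. For $g\ge h$, apply Lemma 2 at the points $g+a$ and $g+e$. It gives
$$\pm\langle b,\mu(g+a)-\mu(g+e)\rangle\le-\langle Wa,\mu(g+a)-\mu(g+e)\rangle\lesssim T^{-1}.$$
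Integrating along $g=h+\lambda b$, $0\le\lambda\le1$, we obtain
$$\pm\bigl[\Psi(h+a)-\Psi(h+a+b)-\Psi(h+e)+\Psi(h+e+b)\bigr]\lesssim T^{-1}.$$
By (3.2), deleting $e$ changes the bracket by $O(T^{-1})$. Both signs are allowed, so
$$|\Psi(h)+\Psi(h+a+b)-\Psi(h+a)-\Psi(h+b)|\lesssim T^{-1}.\tag{3.3}$$

**Step 3: removing the raised constraints.** The bound $\Psi(h)\lesssim T$ forces $h\ge-O(\sqrt T)$. By Gaussian concentration, $\Psi(0)\lesssim T$ forces $\mathbb E\max_sX_s\lesssim\sqrt T$. Concentration then gives
$$\mathbb P(X_s>h_s+T\text{ for some }s)\le e^{-T^2/4}.$$
All probabilities in (3.3) are at least $e^{-O(T)}$. Hence $\Psi(h+a)$, $\Psi(h+b)$ and $\Psi(h+a+b)$ equal $\Psi_{M\cup B}(h)$, $\Psi_{A\cup M}(h)$ and $\Psi_M(h)$ respectively, up to $O(T^{-1})$. Since $T^{-1}\le\varepsilon_\alpha(T)$, the theorem follows. $\square$

## 4. Stationary and self-similar processes

Constants may now depend on the process and on $z$. Take $\tau(t)=t$.

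Under the hypotheses of Theorem 1 or Theorem 2, the spectral density is continuous and positive at $0$. It is therefore bounded below on some interval $[-\omega_0,\omega_0]$ with $0<\omega_0\le1$. For every finitely supported real $p$, with $\hat p(\omega)=\sum_sp_se^{i\omega s}$, it follows that
$$\langle p,Cp\rangle\gtrsim\int_{-\omega_0}^{\omega_0}|\hat p(\omega)|^2\,d\omega.\tag{4.1}$$

Taking $p$ to be a difference of two point masses gives (R2). To get (R3), insert the factor $1-|\omega|/\omega_0$ in the integral. The resulting Fejér kernel is nonnegative, and bounded below by a positive constant on $[-1,1]$.

Choose $z_0$ with $\mathbb P(\sup_{[0,1]}|X|\le z_0)\ge\frac12$. Symmetric convex events are positively correlated under centred Gaussian measures [R]. Hence $\Psi_I(z_0)\le(1+|I|)\log2$ for every interval $I$. By Lemma 4 and stationarity, for each fixed $z$,
$$\Psi_I(z)\lesssim1+|I|.\tag{4.2}$$

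### Proof of Theorem 1

Let $\psi=-\log p_z$. For $a,b\in[0,3T]$, apply Theorem 5 with $A=[-a,0)$, $M=[0,T]$ and $B=(T,T+b]$. It gives
$$|\psi(T+a+b)-\psi(T+a)-\psi(T+b)+\psi(T)|\le\varepsilon,\qquad\varepsilon=O(\varepsilon_\alpha(T)).$$
Define
$$e(a)=\psi(T+a)-\psi(T)-\frac aT\bigl(\psi(2T)-\psi(T)\bigr).$$
Then $e(T)=0$ and $|e(a+b)-e(a)-e(b)|\le\varepsilon$. In particular, $|e(a+T)-e(a)|\le\varepsilon$.

Let $m=\sup_{[0,T]}|e|$, which is finite by (4.2). For $a\in[0,T]$ we have $2|e(a)|\le|e(2a)|+\varepsilon\le m+2\varepsilon$. Hence $m\le2\varepsilon$, and $|e|\le4\varepsilon$ on $[0,3T]$.

Thus on $[2^k,2^{k+2}]$ the function $\psi$ is within $O(\varepsilon_\alpha(2^k))$ of an affine function. Compare two consecutive such functions on $[2^{k+1},2^{k+2}]$. Their slopes differ by $O(2^{-k}\varepsilon_\alpha(2^k))$ and their intercepts by $O(\varepsilon_\alpha(2^k))$. Since $\sum_{j\ge k}\varepsilon_\alpha(2^j)\lesssim\varepsilon_\alpha(2^k)$, slopes and intercepts converge, and
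$$\psi(T)=\theta_zT-\log c_z+O(\varepsilon_\alpha(T)).$$
Finally, $X$ is ergodic because $r(t)\to0$. So $\psi(T)\to\infty$, and $\theta_z>0$. $\square$

### Proof of Theorem 3

Put $h(t)=e^{-Ht}$ and
$$\chi(T)=-\log\mathbb P\bigl(\sup\nolimits_{[0,e^T]}Y\le1\bigr)=\Psi_{(-\infty,T]}(h).$$
Let $T$ be large and $T\le T'\le2T$. By self-similarity and Gaussian concentration,
$$\mathbb P(X_t>h(t)\text{ for some }t\le-T)=\mathbb P\bigl(\sup\nolimits_{[0,1]}Y>e^{HT}\bigr)\le e^{-T^2}.$$
By (4.2) and $h\ge0$, discarding the times before $-T$ changes $\chi(T)$ and $\chi(T')$ by $O(T^{-1})$.

Apply Theorem 5 with $A=[-T,T/2)$, $M=[T/2,T]$ and $B=(T,T']$. It gives
$$\chi(T')-\chi(T)=\Psi_{[T/2,T']}(h)-\Psi_{[T/2,T]}(h)+O(\varepsilon_\alpha(T)).$$
By Lemma 4, replacing $h$ by $0$ on the right costs $O(Te^{-HT/2})$. Theorem 1 then yields
$$\chi(T')-\chi(T)=\theta_0(T'-T)+O(\varepsilon_\alpha(T)).$$
Summing over dyadic scales shows that $\chi(T)-\theta_0T$ converges, with error $O(\varepsilon_\alpha(T))$.

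For fractional Brownian motion and $t\ge0$,
$$r(t)=\tfrac12e^{-Ht}+\tfrac12e^{Ht}\bigl(1-(1-e^{-t})^{2H}\bigr).$$
This is positive and decays exponentially, so we may take $\alpha=3$. Molchan's theorem identifies $\theta_0=1-H$. $\square$

### Proof of Theorem 2

Let $S\subset(0,T]$ be finite and contain the integers in $[1,T]$. By (4.1), the covariance $C$ on $S$ is positive definite. Write $\mu=\mu(0)$, and regard $\mu$ as a measure on $S$.

For a unit interval $I$, (2.1), Slepian's inequality and (4.2) give
$$\mu(I)\le\Psi_S(-\mathbf 1_I)-\Psi_S(0)\le\Psi_{S\cap I}(-1)\lesssim1 .$$
Since $r\ge0$, the probability that the other coordinates are nonpositive, given $X_t=x$, is nonincreasing in $x$. Thus (2.2) gives
$$\sum_sr(t-s)\mu_s=-\mathbb E[X_t\mid X\le0\text{ on }S]\ge-\mathbb E[X_t\mid X_t\le0]=\sqrt{2/\pi}\qquad(t\in S).$$
These two bounds and $\alpha>1$ give a constant $L$ such that
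$$\mu([t-L,t+L])\ge\tfrac12\qquad(t\in S).\tag{4.3}$$

Let $a(x)=(\sin x/x)^4$. For $s,t\ge0$ and a small constant $\kappa>0$, define
$$\Delta(s,t)=\kappa\int_0^{\omega_0/4}\lambda\,a(\lambda s)a(\lambda t)\,d\lambda\asymp\kappa(1+s+t)^{-2}.$$
The Fourier transform of $a$ is bounded and supported in $[-4,4]$. Hence, for all real $p$,
$$\lambda\Bigl(\sum_sp_sa(\lambda s)\Bigr)^2\lesssim\int_{-4\lambda}^{4\lambda}|\hat p|^2 .$$
By (4.1) and the lower bound on $r$, we can fix $\kappa$ so that $0\preceq\Delta\preceq C$ and $\Delta(s,t)\le r(s+t)$. By (4.3), $\langle\mu,\Delta\mu\rangle\gtrsim\log T$.

Let $U,V,V'$ be independent centred Gaussian vectors with covariances $\Delta$, $C-\Delta$ and $C-\Delta$. Put $F=\mathbb P(U+V\le0\mid U)$. Slepian's inequality, comparing $((X_s),(X_{-s}))_{s\in S}$ with $(U+V,U+V')$, gives
$$P_{S\cup(-S)}(0)\ge\mathbb EF^2 .$$
Gaussian regression and (2.2) give $\mathbb E[FU]=-P_S(0)\Delta\mu$. The Cauchy–Schwarz inequality for $F$ and $\langle\mu,U\rangle$ now yields
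$$\mathbb EF^2\ge P_S(0)^2\langle\mu,\Delta\mu\rangle\gtrsim P_S(0)^2\log T .$$
Let $S$ increase to a dense subset of $(0,T]$. $\square$

**Remark (largest gaps between zeros).** Assume the hypotheses of the main theorem of [FM], and let $\mathcal L_R$ be the largest gap between zeros in $[0,R]$. Feng and Muirhead show that $p_0$ is convex and differentiable, and that $-\log(-2p_0'(\mathcal L_R))-\log R$ converges to the standard Gumbel law. When Theorem 1 applies, convexity gives $-p_0'(T)\sim c_0\theta_0e^{-\theta_0T}$. Hence $\theta_0\mathcal L_R-\log(2c_0\theta_0R)$ has the same limit. Up to the additive constant, this is the linear normalisation they anticipated.

## 5. Proof of Theorem 4

Let $q_n=\mathbb P(f_n<0\text{ on }\mathbb R)$. The probability of no real zero is the sum of $q_n$ for the coefficients $(\xi_k)$ and $q_n$ for $(-\xi_k)$. So it suffices to treat $q_n$.

Let $N$ be large, $T=\log N$ and $\varepsilon=\varepsilon_3(T)$. All estimates below are uniform over even $n\in[N,N^{1.1}]$. Write $a\approx b$ if $a=(1+O(\varepsilon))b+O(N^{-3})$. Call an event *negligible* if its probability is $O(N^{-3})$. We will show that
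$$q_n\approx\gamma_N\,n^{-4\theta_*},\qquad\text{with }\gamma_N\text{ independent of }n.\tag{5.1}$$

This suffices. By (1.1), $q_n\ge1/n$, so the additive error can be absorbed. Thus $\log(n^{4\theta_*}q_n)$ oscillates by $O(\varepsilon)$ on $[N,N^{1.1}]$. Summing over the overlapping ranges given by $N=\exp(1.05^j)$ proves convergence at the stated rate.

### Step 1: making the middle coefficients Gaussian

Put $m=2\lfloor N^{1/10}\rfloor$ and $\nu=n-2m$. Call an index $k$ *outer* if $k<m$ or $k>n-m$. With standard normal variables $g_k$, independent of each other and of the outer coefficients, define
$$Y(x)=\sum_{k\text{ outer}}\xi_kx^k,\qquad G(x)=\sum_{k=0}^\nu g_kx^k,\qquad F(x)=Y(x)+x^mG(x).$$
We claim that $q_n\approx\mathbb P(F<0\text{ on }\mathbb R)$.

By Sakhanenko's theorem [Sa], for each $p>2$ and each $l$, one can couple $l$ i.i.d. copies $\xi_i$ with i.i.d. standard normals $g_i$ so that
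$$\mathbb E\max_{j\le l}\Bigl|\sum_{i\le j}(\xi_i-g_i)\Bigr|^p\le c_p\,l\,\mathbb E|\xi_0|^p .$$
Apply this with large $p$, separately to the even and the odd middle indices. Outside a negligible event, the partial sums differ by at most $N^{1/100}$. Summation by parts then gives
$$|f_n(x)-F(x)|\le E(x):=4N^{1/100}\max(x^m,x^{n-m})\qquad(x\in\mathbb R).$$

We absorb this error by raising the outer coefficients slightly. Independently for each even outer index, with probability $m^{-3/4}$, replace $\xi_k$ by the maximum of $\xi_k$ and an independent copy. Call the resulting polynomials $f_n^+$ and $F^+$.

Each of the two ends has $m/2$ even outer indices. By a binomial tail bound, outside a negligible event the total increase at each end is $\gtrsim m^{1/4}$, and so exceeds $4N^{1/100}$. Both polynomials then increase by at least $E(x)$ at every real $x$. Therefore, outside a negligible event,
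$$f_n^+\ge F\qquad\text{and}\qquad F^+\ge f_n .\tag{5.2}$$

The new coefficient law has density $\Lambda=\prod_k(1+m^{-3/4}\varphi(\xi_k))$ with respect to the old one. The product is over the $m$ even outer indices, and
$$\varphi(y)=\mathbb P(\xi_0<y)-\mathbb P(\xi_0>y).$$
Here $|\varphi|\le1$ and $\mathbb E\varphi(\xi_0)=0$. By Hoeffding's inequality, the event $\sum_k\varphi(\xi_k)<-m^{5/8}$ is negligible. Outside it, $\log\Lambda\ge-2m^{-1/8}$. With (5.2), this gives
$$\mathbb P(F<0)\ge\mathbb P(f_n^+<0)-O(N^{-3})\ge e^{-2m^{-1/8}}\,\mathbb P(f_n<0)-O(N^{-3}).$$
The same holds with $F$ and $f_n$ interchanged. This proves the claim.

### Step 2: a logarithmic clock

Let $S=\mathbb R\setminus\{0\}$, and put
$$\sigma(x)^2=\sum_{k=0}^\nu x^{2k},\qquad X_x=\frac{G(x)}{\sigma(x)},\qquad h(x)=-\frac{Y(x)}{x^m\sigma(x)} .$$
Then $F<0$ on $\mathbb R$ exactly when $\xi_0<0$ and $X<h$ on $S$. We verify (R1)–(R3) for $X$, with $\alpha=3$ and an absolute constant $K$.

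Write $u(x)=|\log|x||$ and
$$\ell(x)=\sigma(e^{-u(x)})^2\asymp\min(\nu,\,1+1/u(x)).$$
The unit vectors $v_x(k)=x^k/\sigma(x)$, $0\le k\le\nu$, satisfy $C(x,y)=\langle v_x,v_y\rangle$. Put $j_k=\min(k,\nu-k)$ and $L_k=\log(1+j_k)$, and define
$$\tau(x)=\sum_kL_k\,v_x(k)^2\in[0,2T].$$
Considering $u\ge1/\nu$ and $u<1/\nu$ separately, we get $v_x(k)^2\le\ell^{-1}e^{-2uj_k}\lesssim\ell^{-1}e^{-cj_k/\ell}$ for an absolute $c>0$. Hence
$$\sum_kv_x(k)^2e^{|L_k-\log\ell|/2}\lesssim\frac1\ell\sum_{j\ge0}e^{-cj/\ell}\Bigl(\sqrt{\tfrac{1+j}{\ell}}+\sqrt{\tfrac{\ell}{1+j}}\Bigr)\lesssim1 .$$
It follows that
$$\tau(x)=\log\ell(x)+O(1),\qquad\sum_kv_x(k)^2e^{|L_k-\tau(x)|/2}\lesssim1.\tag{5.3}$$

*(R1).* We have $d\le|L_k-\tau(x)|+|L_k-\tau(y)|$ for each $k$. So (5.3) and the Cauchy–Schwarz inequality give $|C(x,y)|\lesssim e^{-d/4}$.

*(R2).* We have
$$\tau(y)-\tau(x)=\sum_k(L_k-\tau(x))\,(v_y(k)+v_x(k))\,(v_y(k)-v_x(k)).$$
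By (5.3), $d\lesssim(1+d)\|v_x-v_y\|$. Since $\|v_x-v_y\|^2=2(1-C(x,y))$, this is (R2).

*(R3).* Since $\nu$ is even, $C>0$. For $0<x\le y\le1$,
$$C(x,y)=\frac{\sigma(\sqrt{xy})^2}{\sigma(x)\sigma(y)}\ge\sqrt{\ell(x)/\ell(y)} .$$
Also $C(x,y)=C(-x,-y)=C(1/x,1/y)$. So each unit block of $\tau$ splits into four parts, within each of which $C\gtrsim1$. This gives (R3).

By (1.1) for Gaussian coefficients, $P_D(0)\ge N^{-1.1}$ for all $D\subset S$. Lemma 4 also gives, for every $D\subset S$ and every continuous barrier $g$,
$$P_D(g-T^{-2})\approx P_D(g+T^{-2}).\tag{5.4}$$
Indeed, either both sides are below $N^{-3}$, or their logarithms differ by $O(T^{-1})$. Thus, up to $\approx$, we may interchange strict and weak inequalities. We may also replace $X$ by any process that is uniformly within $T^{-2}$ of it outside a negligible event.

### Step 3: decoupling

Let
$$B=\{u\le N^{-1/2}\},\qquad M=\{N^{-1/2}<u\le N^{3/4}/\nu\},\qquad A=\{u>N^{3/4}/\nu\}.$$
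By (5.3), $\tau\ge0.5\,T-O(1)$ on $B$ and $\tau\le0.35\,T+O(1)$ on $A$.

Outside a negligible event, $\sum_{k\text{ outer}}|\xi_k|\le N^{0.11}$. Condition on outer coefficients that satisfy this bound. On $M\cup B$ we have $mu\le1$ and $\ell\gtrsim N^{1/4}$, so there
$$|h|\lesssim N^{0.11}\ell^{-1/2}=o(T^{-2}).$$
We claim that
$$P_S(h)\approx P_{A\cup M}(h)\,\frac{P_{M\cup B}(0)}{P_M(0)} .$$
If $P_{A\cup M}(h)<N^{-3}$, both sides are below $N^{-3}$. Otherwise Slepian's inequality and (5.4) give $P_S(h)\ge P_{A\cup M}(h)P_B(h)\ge N^{-5}$. In that case the claim follows from Theorem 5 and (5.4).

Averaging over the outer coefficients, we obtain
$$q_n\approx J\,\frac{P_{M\cup B}(0)}{P_M(0)},\qquad J=\mathbb E\bigl[\mathbf 1_{\{\xi_0<0\}}P_{A\cup M}(h)\bigr].\tag{5.5}$$

### Step 4: the three factors

**The factor $J$.** Let $\zeta_0,\dots,\zeta_n$ be the coefficients of $F$. Put $\rho=e^{-N^{-1/2}}$ and
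$$F_0(x)=\sum_{k\le N/4}\zeta_kx^k,\qquad F_1(x)=\sum_{k\le N/4}\zeta_{n-k}x^k .$$
Replace $F(x)$ by $F_0(x)$ for $|x|<\rho$, and by $x^nF_1(1/x)$ for $|x|>1/\rho$. Outside the negligible event $\max_k|\zeta_k|>N$, this changes $X-h=F/(x^m\sigma)$ on $A\cup M$ by at most $N(n+1)\rho^{N/4-m}=o(T^{-2})$. Applying (5.4) conditionally on the outer coefficients gives
$$J\approx J_N:=\mathbb P\bigl(F_0<0\text{ on }\{|x|<\rho\},\ F_1<0\text{ on }\{0<|x|<\rho\}\bigr).$$
The law of $(F_0,F_1)$ does not depend on $n$, so neither does $J_N$.

**The factor $P_{M\cup B}(0)$.** Take independent Brownian motions $\beta_0,\beta_1$, and realise the Gaussian coefficients as
$$g_k=\sqrt{\nu/2}\,\Bigl[\beta_{k\bmod2}\Bigl(\frac{k+2}{\nu}\Bigr)-\beta_{k\bmod2}\Bigl(\frac k\nu\Bigr)\Bigr].$$
The Brownian motions $\beta_\pm=(\beta_0\pm\beta_1)/\sqrt2$ are independent. Put
$$Z_\pm(y)=\Bigl(\int_0^1e^{-2ys}ds\Bigr)^{-1/2}\int_0^1e^{-ys}\,d\beta_\pm(s).$$

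The points of $M\cup B$ are $x=\pm e^{-y/\nu}$ with $|y|\le N^{3/4}$. At such a point, $\sqrt{2/\nu}\,G(x)=\int e_0\,d\beta_0\pm\int e_1\,d\beta_1$ for two step functions $e_0,e_1$. These equal $e^{-ys}\mathbf 1_{[0,1]}(s)(1+O(|y|/\nu))$, except on end intervals of length $O(1/\nu)$, where they are $O(\max(1,e^{-y}))$. Since $\int_0^1e^{-2ys}ds\asymp\max(1,e^{-2y})/(1+|y|)$, it follows that
$$\|X_{\pm e^{-y/\nu}}-Z_\pm(y)\|_{L^2}\lesssim\sqrt{(1+|y|)/\nu}\lesssim N^{-1/8}.$$
Both processes are $O(1)$-Lipschitz in $y$ as maps into $L^2$. By Dudley's bound and Gaussian concentration, their difference is uniformly $o(T^{-2})$ outside a negligible event. Hence (5.4) gives
$$P_{M\cup B}(0)\approx J_N':=\mathbb P\bigl(Z_+(y)\le0\text{ for }|y|\le N^{3/4}\bigr)^2,$$
which does not depend on $n$.

**The factor $P_M(0)$.** Here $\nu N^{-1/2}<|y|\le N^{3/4}$. On $0\le s\le\frac12$, the four processes $\beta_\pm(s)$ and $\beta_\pm(1)-\beta_\pm(1-s)$ are independent Brownian motions. Extend them independently to $[0,\infty)$.

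For $y>\nu N^{-1/2}$, each of the four variables $Z_\pm(y)$, $Z_\pm(-y)$ is within $O(e^{-y/2})$ in $L^2$ of
$$\sqrt{2y}\int_0^\infty e^{-ys}\,d\beta(s),$$
where $\beta$ is the corresponding extension. As before, the error is uniformly $o(T^{-2})$ outside a negligible event.

Under the exponential time change $y=e^t$, these integrals become four independent stationary processes with correlation $\operatorname{sech}(t/2)$. The variable $t$ runs over an interval of length $\log(N^{5/4}/\nu)\asymp T$. Theorem 1 therefore gives an absolute constant $c_*>0$ such that
$$P_M(0)\approx c_*^4\,(\nu/N^{5/4})^{4\theta_*}.$$

Both $P_M(0)$ and $P_{M\cup B}(0)$ are at least $N^{-1.1}$, so their approximations hold with relative error $O(\varepsilon)$. Their ratio in (5.5) is at most $1$, and $\nu=n(1+O(N^{-0.9}))$. Substituting in (5.5) proves (5.1), with
$$\gamma_N=c_*^{-4}J_NJ_N'N^{5\theta_*}.$$
Since $4\theta_*=3/4$, Theorem 4 follows. $\square$
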